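\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{bbm,mathtools}

\newcommand{\op}[1]{\prescript{o}{}{#1}}
\newcommand{\pp}[1]{\prescript{p}{}{#1}}
\newcommand{\one}{\mathbbm 1}
\newcommand{\reals}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}

\begin{document}
\title{Optional projections of processes of finite $p$-variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
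\maketitle

\begin{abstract}
We determine the optional projections of processes whose paths have finite $p$-variation, finite $\Phi$-variation or a prescribed modulus of continuity. An adapted process is such a projection if and only if its conditional increments have the same regularity in the mean, and the two sizes agree up to a universal constant. This extends the Doob--Meyer--Rao theory of quasimartingales to every $p$ and gives a quantitative form of Bismut's theorem on regular processes. It also yields dual spaces for controls of unbounded variation and a Bichteler--Dellacherie theorem for every $p$. In particular, a process is the sum of a local martingale and a process of finite $p$-variation for some $p<2$ if and only if it is a good integrator for integrands of bounded $q$-variation for some $q>2$.
\end{abstract}

\section{Introduction}

Several basic theorems of stochastic analysis identify the image of a class of raw (not necessarily adapted) processes under the optional projection. By the Doob--Meyer decomposition and its extension by Rao \cite{rao69}, processes of integrable variation project onto the quasimartingales of class $(D)$. By Bismut \cite{bis78}, continuous processes with integrable supremum project onto the regular processes. Pennanen and Perkki\"o \cite{pp18} showed that surjectivity of the projection is equivalent to a description of the dual space by optional measures. In this way they found the duals of many spaces of cadlag and regular processes, with singular stochastic control in view. In all these results, a path is measured either by its supremum or by its total variation.

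This paper treats the scale of regularity between these two norms. For an adapted cadlag process $y$ of class $(D)$, let
\[
\Var_p(y):=\sup_{\tau_0\le\dots\le\tau_n}E\sum_{i=1}^n\big|E[y_{\tau_i}-y_{\tau_{i-1}}\mid\F_{\tau_{i-1}}]\big|^p,
\]
where the $\tau_i$ are stopping times. Writing $\|z\|_p$ for the $p$-variation seminorm of a path, our main result (Theorem~\ref{thm:main}) states that
\begin{equation}\label{eq:main}
\Var_p(y)\le\inf\{E\|z\|_p^p\mid \op z=y\}\le 48^p\Var_p(y),\qquad 1\le p<\infty.
\end{equation}
The power may be replaced by any Young function, with the same constant, and the filtration is arbitrary. If $y$ is regular, the processes $z$ in \eqref{eq:main} may be taken continuous. There is a parallel statement for moduli of continuity. For instance, if $|E[y_t-y_s\mid\F_s]|\le(t-s)^\alpha$ for all $s\le t$, then $y$ is the projection of a process whose paths are $\alpha$-H\"older with constant $48$.

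For $p=1$, one writes $y=M+A$, where $M$ is a martingale and $A$ the compensator, and takes $z=M_T+A$. This fails for $p>1$. When $1<p<2$, we show that a compensator still exists and has finite $r$-variation for all $r>p$, but its $p$-variation may be infinite. Thus the optional projection gives an exact description where the additive decomposition does not. Abstract duality does not give \eqref{eq:main} either. It describes the image by testing against integrands whose norm is computed path by path, with knowledge of the future, whereas $\Var_p$ involves only nonanticipating choices.

We also characterize, up to a universal factor, the random variables that can bound the variation of $z$ almost surely. This identifies the dual of a space of adapted controls in a norm that does not bound their total variation. As in \cite{pp18}, the norm over the probability space is that of a general Banach function space, but neither the Doob nor the Choquet property of \cite{pp18} is needed.

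The Bichteler--Dellacherie theorem \cite{bic81,dm82} says that the good integrators for bounded simple integrands are the semimartingales, or equivalently, the processes that are quasimartingales under some equivalent measure. We extend the second description to every $p>1$ (Theorem~\ref{thm:bd}). As a consequence, we obtain an intrinsic characterization of the {\em Young semimartingales} of Friz and Zorin-Kranich \cite{fz23}. These are defined as the sums of a local martingale and an adapted process of finite $p$-variation for some $p<2$. They turn out to be exactly the good integrators for integrands of bounded $q$-variation for some $q>2$.

Decompositions beyond semimartingales go back to the work of F\"ollmer \cite{fol81}, Graversen and Rao \cite{gr85} and Bertoin \cite{ber89}. More recently, Doob--Meyer decompositions have been derived from stochastic sewing \cite{le20,fhl21,dfp26}, under moment bounds given by deterministic control functions. Our decomposition in Section~\ref{sec:dd} is a variant of these in which the control is random and is constructed from $y$. We are not aware of earlier versions of \eqref{eq:main} or of the characterizations of integrators for $p>1$. A related comparison of anticipating and nonanticipating decisions appears in online matching with concave delay costs \cite{arv21}.

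The proofs take the case $p=1$ as given and combine several known devices. A multiple stopping problem, treated as in \cite{elk81}, provides a random clock. In this clock we use resolvents of conditioned shifts in the spirit of Kurtz \cite{kur75}. The process is then split into scales as in real interpolation, with the discretization of a concave function used in \cite{bk91}. The changes of measure come from Yan's theorem \cite{yan80}, as in the usual proof of the Bichteler--Dellacherie theorem. We have not tried to optimize the constants.

Section~\ref{sec:var} fixes the notation. Section~\ref{sec:clock} constructs raw processes with a given modulus, and Section~\ref{sec:mean} deduces the main result. Sections~\ref{sec:regular} and \ref{sec:dual} deal with regular processes and with dual spaces. Sections~\ref{sec:dd} and \ref{sec:int} contain the applications to the Doob decomposition and to integrators.

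\section{Pathwise and mean variation}\label{sec:var}

Let $(\Omega,\F,P)$ be a complete probability space with a filtration $(\F_t)_{t\in[0,T]}$ satisfying the usual conditions, where $T<\infty$. We use the general theory of processes as presented in \cite{dm82,js03}. The set of stopping times with values in $[0,T]$ is denoted by $\T$, and $E_\tau:=E[\,\cdot\mid\F_\tau]$. A {\em partition} is a finite sequence $\tau_0\le\dots\le\tau_n$ in $\T$. Given one, we write $\Delta_ix:=x_{\tau_i}-x_{\tau_{i-1}}$. We let $\TT$ consist of $T$ and the rational points of $[0,T]$.

Let $D$ be the space of real cadlag functions on $[0,T]$ with the supremum norm $\|\cdot\|$. Let $L^1(D)$ be the space of raw cadlag processes $z$ with $E\|z\|<\infty$, and $\D^1$ the space of adapted cadlag processes of class $(D)$. Optional and predictable projections are denoted by $\op z$ and $\pp z$. The optional projection maps $L^1(D)$ into $\D^1$. We call $z\in L^1(D)$ a {\em lifting} of $y\in\D^1$ if $\op z=y$. By right-continuity, it suffices that $E_tz_t=y_t$ for all $t\in\TT$.

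Throughout, $\Phi:\reals\to\reals_+$ is an even convex function that vanishes at the origin and only there. For $x\in D$, let
\[
v_\Phi(x):=\sup_{t_0<\dots<t_n}\sum_{i=1}^n\Phi(x_{t_i}-x_{t_{i-1}}),\qquad\|x\|_\Phi:=\inf\{c>0\mid v_\Phi(x/c)\le1\}.
\]
For $y\in\D^1$ and $\sigma\le\tau$ in $\T$, let $\delta y(\sigma,\tau):=E_\sigma[y_\tau-y_\sigma]$, and write $\delta_iy:=\delta y(\tau_{i-1},\tau_i)$ along a partition. The {\em mean $\Phi$-variation} of $y$ is
\[
\Var_\Phi(y):=\sup E\sum_{i=1}^n\Phi(\delta_iy),
\]
where the supremum is over all partitions. When $\Phi=|\cdot|^p$, we write $\|x\|_p$ and $\Var_p(y)$. Note that $\Var_p^{1/p}$ is a seminorm. Adding a martingale to $y$ does not change $\delta y$. Stopping $y$ at $\rho\in\T$ replaces $\delta y(\sigma,\tau)$ by $\delta y(\sigma\wedge\rho,\tau\wedge\rho)$, so it does not increase $\Var_\Phi$.

If $z$ is a lifting of $y$, then $\delta y(\sigma,\tau)=E_\sigma[z_\tau-z_\sigma]$. Jensen's inequality thus gives the following.

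\begin{lemma}\label{lem:easy}
If $z$ is a lifting of $y$, then $E_{\tau_0}\sum_i\Phi(\delta_iy)\le E_{\tau_0}v_\Phi(z)$ for every partition. In particular, $\Var_\Phi(y)\le Ev_\Phi(z)$.
\end{lemma}

\section{Optional projection under a clock condition}\label{sec:clock}

This section constructs liftings with a prescribed modulus of continuity relative to a random clock. A {\em clock} is a nondecreasing predictable cadlag process $V$ with $V_0=0$ and $EV_T<\infty$. A {\em modulus} is a continuous nondecreasing concave function $\phi:\reals_+\to\reals_+$ that vanishes at the origin and only there. The function $\psi(h):=\phi(h)/h$ is then nonincreasing. We denote the limits at infinity by $\phi(\infty)$ and $\psi(\infty)$. We fix $V$ and $\phi$ and study the condition
\begin{equation}\label{eq:clock}
|\delta y(\sigma,\tau)|\le\phi(E_\sigma[V_\tau-V_\sigma])\qquad\text{for all }\sigma\le\tau\text{ in }\T.
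\end{equation}
We say that $w\in\D^1$ has {\em drift} $g$ if $g$ is bounded and predictable and $w-\int_{(0,\cdot]}g\,dV$ is a martingale.

Given $\lambda>0$, the {\em discount factor} with rate $\lambda$ is
\[
G_t:=e^{-\lambda V^c_t}\prod_{s\le t}(1+\lambda(V_s-V_{s-}))^{-1},
\]
where $V^c$ is the continuous part of $V$. It is strictly positive, nonincreasing, predictable and cadlag, with $G_0=1$ and $dG=-\lambda G\,dV$. Integration by parts gives
\begin{equation}\label{eq:ibp}
d(Gx)=G(dx-\lambda x_-dV)
\end{equation}
for every semimartingale $x$ and, pathwise, for every cadlag $x$ of finite variation.

\begin{lemma}\label{lem:approx}
Let $y\in\D^1$ satisfy \eqref{eq:clock} and $y_T=0$. For every $h>0$, there is a $y^h\in\D^1$ with $y^h_T=0$ and $|y-y^h|\le\phi(h)$ that has a drift bounded by $\psi(h)$.
\end{lemma}

\begin{proof}
Let $G$ have rate $\lambda=1/h$, and set $y_{\infty-}:=y_T=0$ and $V_{\infty-}:=V_T$. Fix $t$ and, for $u\in(0,1)$, let
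\[
\rho_u:=\inf\{s\in(t,T]\mid G_s\le uG_t\},
\]
where $\inf\emptyset=\infty$. Since $G$ is predictable and right-continuous, $\rho_u$ is a predictable time with $\rho_u>t$. For $s\in[t,T]$, the set $\{u\mid\rho_u>s\}$ has Lebesgue measure $G_s/G_t$. Thus
\begin{align}
\int_0^1y_{\rho_u-}du&=\frac1{G_t}\int_{(t,T]}\lambda Gy_-dV,\label{eq:rho1}\\
\int_0^1(V_{\rho_u-}-V_t)du&=\frac1{G_t}\int_{(t,T]}G\,dV\le h.\label{eq:rho2}
\end{align}
Announcing $\rho_u$ and using Fatou's lemma, we get $E|y_{\rho_u-}|\le\sup_{\tau\in\T}E|y_\tau|$. By \eqref{eq:rho1} for $|y|$ and $t=0$, the variable $\int_{(0,T]}\lambda Gy_-dV$ is integrable. Let $N$ be the martingale that it closes, and define
\[
y^h:=\frac1G\Big(N-\int_{(0,\cdot]}\lambda Gy_-dV\Big).
\]
This is a semimartingale with $y^h_T=0$ and $y^h_t=E_t\int_0^1y_{\rho_u-}du$.

Choose $a,b\ge0$ such that $\phi(r)\le a+br$ for all $r$, with equality at $r=h$. For $B\in\F_t$ and $\tau\ge t$ in $\T$, \eqref{eq:clock} gives
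\[
|E[\one_B(y_\tau-y_t)]|\le E[\one_B(a+b(V_\tau-V_t))].
\]
Take $\tau=(\rho^\nu\vee t)\wedge T$, where $(\rho^\nu)$ announces $\rho_u$. Since $y$ is of class $(D)$, the inequality holds in the limit, with $\rho_u-$ in place of $\tau$. Integrating over $u$ and using \eqref{eq:rho2}, we obtain $|E[\one_B(y^h_t-y_t)]|\le\phi(h)P(B)$. Since $B$ and $t$ were arbitrary, $|y^h-y|\le\phi(h)$. In particular, $y^h\in\D^1$.

By \eqref{eq:ibp}, $dy^h=G^{-1}dN+g\,dV$, where $g:=\lambda(y^h_--y_-)$ is bounded by $\psi(h)$. The local martingale $y^h-\int g\,dV$ is of class $(D)$, so it is a martingale.
\end{proof}

The next lemma gives a lifting that respects a bound on the process and a bound on its drift at the same time. One may take $\gamma=1$ until Section~\ref{sec:dual}.

\begin{lemma}\label{lem:lift}
Let $w\in\D^1$ satisfy $w_T=0$ and $|w|\le a$ and have a drift $g$ with $|g|\le b$, where $a\in(0,\infty]$ and $b\in(0,\infty)$. Let $\gamma$ be a measurable process with $0\le\gamma\le\kappa$ and $\pp\gamma=1$. Then $w$ has a lifting $z$ with $z_T=0$ and
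\[
|z_t-z_s|\le4\kappa\min\{a,b(V_t-V_s)\}\qquad\forall s\le t.
\]
If $a<\infty$ and $\gamma$ vanishes on $[0,\rho)$ for a random time $\rho\le T$, then the total variation of $z$ on $[0,\rho)$ is at most $2\kappa a$.
\end{lemma}

\begin{proof}
Since $V$ is predictable and $\pp\gamma=1$, we have
\begin{equation}\label{eq:gamma}
E_t\int_{(t,T]}\gamma F\,dV=E_t\int_{(t,T]}F\,dV
\end{equation}
for every bounded predictable $F$. If $a=\infty$, we may thus take $z_t=-\int_{(t,T]}\gamma g\,dV$. Otherwise, let $G$ have rate $\lambda=b/a$, let $f:=\lambda w_--g$ and define
\[
z_t:=\frac1{G_t}\int_{(t,T]}\gamma Gf\,dV.
\]
By \eqref{eq:ibp}, $Gw+\int Gf\,dV$ is a local martingale. It is bounded, since $|f|\le2b$ and $\int G\,dV\le1/\lambda$. Thus $G_tw_t=E_t\int_{(t,T]}Gf\,dV$, and \eqref{eq:gamma} gives $w_t=E_tz_t$.

We have $|z|\le2\kappa b/\lambda=2\kappa a$. By \eqref{eq:ibp}, $dz=(\lambda z_--\gamma f)dV$, and the density here is bounded by $4\kappa b$. This proves the bound on the increments. If $\gamma$ vanishes on $[0,\rho)$, then $Gz$ is constant there, so $z$ is monotone on $[0,\rho)$ and does not change sign. This proves the last claim.
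\end{proof}

\begin{theorem}\label{thm:clock}
Let $y\in\D^1$. If $y$ has a lifting $z$ with $|z_t-z_s|\le\phi(V_t-V_s)$ for all $s\le t$, then \eqref{eq:clock} holds. Conversely, if \eqref{eq:clock} holds, then $y$ has a lifting $z$ with $z_T=y_T$ such that, almost surely,
\begin{equation}\label{eq:modulus}
|z_t-z_s|\le48\,\phi(V_t-V_s)\qquad\forall s\le t.
\end{equation}
\end{theorem}

\begin{proof}
The first claim is Jensen's inequality. For the second, we may assume that $y_T=0$, since the martingale $E_ty_T$ is lifted by the constant process $y_T$. Besides the processes $y^h$ of Lemma~\ref{lem:approx}, we use $y^\infty:=0$. It has the same properties, since \eqref{eq:clock} with $\tau=T$ gives $|y|\le\phi(\infty)$.

Fix $h_0>0$ and define
\[
h_{k+1}:=\inf\{h>h_k\mid\phi(h)\ge2\phi(h_k),\ \psi(h)\le\psi(h_k)/2\}.
\]
The sequence ends if $h_{k+1}=\infty$. If $h_{k+1}$ is finite, both inequalities hold at $h_{k+1}$, at least one of them is an equality, and $h_{k+1}\ge4h_k$. Whether $h_{k+1}$ is finite or not,
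\begin{equation}\label{eq:alt}
\phi(h_{k+1})\le2\phi(h_k)\quad\text{or}\quad\psi(h_k)\le2\psi(h_{k+1}).
\end{equation}
The process $w_k:=y^{h_k}-y^{h_{k+1}}$ is bounded by $a_k:=2\phi(h_{k+1})$ and has a drift bounded by $b_k:=2\psi(h_k)$. We claim that
\begin{equation}\label{eq:sum}
\sum_k\min\{a_k,b_kr\}\le12\phi(r)\qquad\forall r>0.
\end{equation}
If $r<h_0$, the sum is at most $4\psi(h_0)r\le4\phi(r)$. If $h_j\le r<h_{j+1}$, then
\[
\sum_{k<j}a_k\le4\phi(h_j)\le4\phi(r),\qquad\sum_{k>j}b_kr\le4\psi(h_{j+1})r\le4\phi(r),
\]
while $\min\{a_j,b_jr\}\le4\phi(r)$ by \eqref{eq:alt}. This proves \eqref{eq:sum}.

Let $z_k$ be the lifting of $w_k$ given by Lemma~\ref{lem:lift} with $\gamma=1$. Since $\|z_k\|\le4b_kV_T$, the series $\sum_kz_k$ converges in $L^1(D)$. By \eqref{eq:sum}, its sum satisfies \eqref{eq:modulus}. It is a lifting of $y^{h_0}$. This is clear if the sequence $(h_k)$ ends, and otherwise it follows from $E|y^{h_k}_t|\le\psi(h_k)EV_T\to0$.

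Let $z^\nu$ be the lifting so obtained for $h_0=1/\nu$. We have $\|z^\nu\|\le48\phi(V_T)\in L^1$. Apply weak compactness in $L^2$ and Mazur's theorem to the uniformly bounded processes $z^\nu/(1+\phi(V_T))$, restricted to the countable set $\TT$. This gives convex combinations of $z^\nu,z^{\nu+1},\dots$ that converge almost surely at every $t\in\TT$. The limit $z$ satisfies \eqref{eq:modulus} on $\TT$ and $z_T=0$. Since $V$ is cadlag, $z$ extends by right limits to a cadlag process that satisfies \eqref{eq:modulus} on $[0,T]$. Finally, $|y-y^{1/\nu}|\le\phi(1/\nu)\to0$, so $E_tz_t=y_t$ for $t\in\TT$ by dominated convergence.
\end{proof}

When $V_t=t$, the times $\rho_u$ in Lemma~\ref{lem:approx} are deterministic, and the above proofs use \eqref{eq:clock} only at deterministic times. We thus get the following.

\begin{corollary}\label{cor:holder}
If $y\in\D^1$ satisfies $|E_s[y_t-y_s]|\le\phi(t-s)$ for all $s\le t$, then it is the optional projection of a process whose paths have the modulus of continuity $48\phi$.
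\end{corollary}

The following variant will be needed in Section~\ref{sec:dual}.

\begin{lemma}\label{lem:variant}
Let $y\in\D^1$ satisfy \eqref{eq:clock} with a bounded $\phi$. Let $\gamma$ be as in Lemma~\ref{lem:lift} and vanish on $[0,\rho)$. Then $y$ has a lifting $z$ with $|z_t-z_s|\le48\kappa\phi(V_t-V_s)$ for all $s\le t$, whose total variation on $[0,\rho)$ is at most $12\kappa\phi(\infty)$.
\end{lemma}

\begin{proof}
Repeat the proof of Theorem~\ref{thm:clock} with the given $\gamma$. Since $\sum_ka_k\le6\phi(\infty)$, the total variation of each $z^\nu$ on $[0,\rho)$ is at most $12\kappa\phi(\infty)$. This bound is preserved by convex combinations, pointwise limits on $\TT$ and extension by right limits.
\end{proof}

\section{Processes of finite mean variation}\label{sec:mean}

This section proves the main result by constructing a clock from the process itself. Let $y\in\D^1$ with $\Var_\Phi(y)<\infty$. For $\sigma\in\T$, define
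\[
S(\sigma):=\esssup E_\sigma\sum_i\Phi(\delta_iy),
\]
where the essential supremum is over the partitions with $\tau_0\ge\sigma$.

\begin{lemma}\label{lem:value}
There is a clock $V$ such that, for all $\sigma\le\tau$ in $\T$,
\[
\Phi(\delta y(\sigma,\tau))\le E_\sigma[V_\tau-V_\sigma]\le S(\sigma)-E_\sigma S(\tau).
\]
In particular, $EV_T\le\Var_\Phi(y)$.
\end{lemma}

\begin{proof}
Two partitions starting after $\sigma$ can be given the same length by repeating times, and then be pasted along any set in $\F_\sigma$. Thus the family defining $S(\sigma)$ is directed upwards, and $S(\sigma)=S(\sigma')$ on $\{\sigma=\sigma'\}$. It follows that $ES(\sigma)$ is the supremum of $E\sum_i\Phi(\delta_iy)$ over the partitions starting after $\sigma$. Putting $\sigma$ and $\tau$ in front of a partition that starts after $\tau$, we also get
\begin{equation}\label{eq:dp}
S(\sigma)\ge\Phi(\delta y(\sigma,\tau))+E_\sigma S(\tau).
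\end{equation}

Let $\sigma^\nu\searrow\sigma$, and let $(\tau_i)$ be a partition starting after $\sigma$. Since the filtration and $y$ are right-continuous and $y$ is of class $(D)$, we have $\delta y(\tau_{i-1}\vee\sigma^\nu,\tau_i\vee\sigma^\nu)\to\delta_iy$ in $L^1$. Fatou's lemma and \eqref{eq:dp} give $ES(\sigma^\nu)\to ES(\sigma)$. Thus the supermartingale $t\mapsto S(t)$ has a cadlag version $(S_t)$, and $S_\sigma=S(\sigma)$ when $\sigma$ takes finitely many values. For general $\sigma$, take such times $\sigma^\nu\searrow\sigma$. Then $S(\sigma)\ge E_\sigma S_{\sigma^\nu}$ gives $S(\sigma)\ge S_\sigma$ by Fatou's lemma, while $ES(\sigma)=\lim ES_{\sigma^\nu}\le ES_\sigma$. Hence $S_\sigma=S(\sigma)$.

By the Doob--Meyer theorem, $S=N-V$ for a local martingale $N$ and a nondecreasing predictable cadlag $V$ with $V_0=0$. Being nonnegative, $N$ is a supermartingale. This shows that $V_T$ is integrable and gives the second inequality. For the first, take $\rho^\nu\in\T$ that reduce $N$ and increase to $T$, with $P(\rho^\nu=T)\to1$. Applying \eqref{eq:dp} to $\sigma\wedge\rho^\nu$ and $\tau\wedge\rho^\nu$ gives
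\[
\Phi(E_\sigma[y_{\tau\wedge\rho^\nu}-y_\sigma])\le E_\sigma[V_\tau-V_\sigma]\quad\text{on }\{\sigma\le\rho^\nu\}.
\]
Since $y_{\tau\wedge\rho^\nu}\to y_\tau$ in $L^1$, the claim follows.
\end{proof}

\begin{theorem}\label{thm:main}
Every $y\in\D^1$ with $\Var_\Phi(y)<\infty$ has a lifting $z$ with $z_T=y_T$ and
\[
Ev_\Phi(z/48)\le\Var_\Phi(y)\le Ev_\Phi(z).
\]
In particular, \eqref{eq:main} holds for all $y\in\D^1$. The optional projections of the $z\in L^1(D)$ with $E\|z\|_p^p<\infty$ are exactly the $y\in\D^1$ with $\Var_p(y)<\infty$.
\end{theorem}

\begin{proof}
The inverse $\phi$ of $\Phi$ on $\reals_+$ is a modulus, and \eqref{eq:clock} holds for it with the clock of Lemma~\ref{lem:value}. The lifting given by Theorem~\ref{thm:clock} satisfies $\Phi((z_t-z_s)/48)\le V_t-V_s$ for all $s\le t$. Thus $v_\Phi(z/48)\le V_T$, which gives the first inequality. The second is Lemma~\ref{lem:easy}.
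\end{proof}

\section{Regular processes}\label{sec:regular}

This section shows that the lifting is continuous whenever this is possible, under a finiteness assumption that is automatic for powers. A process $y\in\D^1$ is {\em regular} if $\pp y=y_-$ on $(0,T]$. Equivalently, $Ey_{\tau^\nu}\to Ey_\tau$ whenever $\tau^\nu\nearrow\tau$ in $\T$; see \cite{bis78} or \cite[VI.50]{dm82}. A process with a continuous lifting is regular, by dominated convergence.

\begin{theorem}\label{thm:reg}
Let $y\in\D^1$ be regular, and assume that $\Var_\Phi(cy)<\infty$ for all $c>0$. Then the clock of Lemma~\ref{lem:value} and the lifting of Theorem~\ref{thm:main} are continuous. In particular, the optional projections of the continuous $z\in L^1(D)$ with $E\|z\|_p^p<\infty$ are exactly the regular processes with $\Var_p(y)<\infty$.
\end{theorem}

\begin{proof}
For $\alpha\le\beta$ in $\T$, let $\Gamma_c(\alpha,\beta)$ be the supremum of $E\sum_i\Phi(c\,\delta_iy)$ over the partitions contained in $[\alpha,\beta]$. This is finite, convex in $c$ and superadditive in the interval, and $ES(\alpha)=\Gamma_1(\alpha,T)$. Let $\tau^\nu\nearrow\tau$ in $\T$.

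We first show that $\Gamma_c(\tau^\nu,\tau)\to0$. Let $\alpha\le\beta\le\tau$ and $\beta^\nu:=(\beta\wedge\tau^\nu)\vee\alpha$. Then $\beta^\nu\nearrow\beta$ and
\[
\delta y(\alpha\wedge\tau^\nu,\beta\wedge\tau^\nu)=\delta y(\alpha,\beta^\nu).
\]
The right side converges in $L^1$, since $y_{\beta^\nu}$ does. The limit is $\delta y(\alpha,\beta)$, as one sees by applying regularity to the times $\beta^\nu\one_B+\alpha\one_{B^c}$ with $B\in\F_\alpha$. Fatou's lemma and superadditivity now give
\[
\Gamma_c(\tau^1,\tau)\le\liminf_\nu\Gamma_c(\tau^1,\tau^\nu)\le\Gamma_c(\tau^1,\tau)-\limsup_\nu\Gamma_c(\tau^\nu,\tau),
\]
which proves the claim.

For any $\alpha\le\beta$ in $\T$,
\[
\delta y(\alpha,\beta)=\delta y(\alpha\wedge\tau,\beta\wedge\tau)+E_\alpha\,\delta y(\alpha\vee\tau,\beta\vee\tau).
\]
By convexity of $\Phi$, we thus have, for $\epsilon\in(0,1)$,
\[
\Gamma_1(\tau^\nu,T)\le\epsilon\,\Gamma_{1/\epsilon}(\tau^\nu,\tau)+(1-\epsilon)\Gamma_{1/(1-\epsilon)}(\tau,T).
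\]
Let $\nu\to\infty$ and then $\epsilon\to0$. A finite convex function of $c$ is continuous, so $\limsup ES(\tau^\nu)\le ES(\tau)$. By Lemma~\ref{lem:value}, $E[V_\tau-V_{\tau^\nu}]\to0$. Thus $V$ does not jump at any predictable time and, being predictable, it is continuous. By \eqref{eq:modulus}, so is $z$.
\end{proof}

\section{Majorants and dual spaces}\label{sec:dual}

This section replaces the expectation in Theorem~\ref{thm:main} by an almost sure bound, which allows for general norms over $\Omega$. Let $\xi\in L^1$ be strictly positive and let $m$ be the martingale $m_t=E_t\xi$. We call $\xi$ a {\em majorant} of $y\in\D^1$ if, for every partition,
\begin{equation}\label{eq:maj}
E_{\tau_0}\sum_im_{\tau_{i-1}}\Phi(\delta_iy/m_{\tau_{i-1}})\le m_{\tau_0}.
\end{equation}

\begin{theorem}\label{thm:maj}
If $y\in\D^1$ has a lifting $z$ with $\|z\|_\Phi\le\xi$, then $\xi$ is a majorant of $y$. Conversely, if $\xi$ is a majorant of $y$, then $y$ has a lifting $z$ with $\|z\|_\Phi\le384\,\xi$.
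\end{theorem}

\begin{proof}
Let $dQ=(\xi/E\xi)dP$ and $y':=y/m$. For $\tau\in\T$ and $c>0$,
\[
E\xi\cdot E^Q\big[|y'_\tau|\one_{\{|y'_\tau|>c\}}\big]\le E\big[|y_\tau|\one_{\{\|y\|>c\inf_tm_t\}}\big],
\]
so $y'$ is of class $(D)$ under $Q$. By the Bayes formula, the conditional increments of $y'$ under $Q$ are $\delta y(\sigma,\tau)/m_\sigma$. Thus \eqref{eq:maj} says that $1$ is a majorant of $y'$ under $Q$. Moreover, $z'$ is a lifting of $y'$ under $Q$ if and only if $\xi z'$ is a lifting of $y$ under $P$. We may therefore assume that $\xi=1$. The first claim then follows from Lemma~\ref{lem:easy}.

For the converse, note that $S(\sigma)\le1$ for all $\sigma$, so the clock of Lemma~\ref{lem:value} satisfies $E_\sigma[V_T-V_\sigma]\le1$. Let $\phi$ be the inverse of $\Phi$. Then \eqref{eq:clock} holds with the bounded modulus $\phi\wedge\phi(1)$. Let
\[
\chi_t:=\one_{\{V_T-V_{t-}\le2\}},\qquad\rho:=\inf\{t\mid\chi_t=1\}\wedge T,
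\]
where $V_{0-}:=0$. Announcing a predictable time $\tau$, we get $E[V_T-V_{\tau-}\mid\F_{\tau-}]\le1$ on $\{\tau\le T\}$. By Markov's inequality and the predictable section theorem, $\pp\chi\ge1/2$. We may thus apply Lemma~\ref{lem:variant} with $\gamma=\chi/\pp\chi$ and $\kappa=2$.

Let $z$ be the resulting lifting, and consider a sum $\sum_i\Phi((z_{t_i}-z_{t_{i-1}})/96)$ for a fixed path. The total variation of $z$ on $[0,\rho)$ is at most $24\phi(1)$, and $\Phi$ is superadditive on $\reals_+$. Thus the terms with $t_i<\rho$ add up to at most $1$. There is at most one term with $t_{i-1}<\rho\le t_i$, and it is at most $1$. The remaining terms add up to at most $V_T-V_\rho\le2$. Hence $v_\Phi(z/96)\le4$, and convexity gives $v_\Phi(z/384)\le1$.
\end{proof}

We now turn to duality. Let $H$ be a function on $[0,T]$ with $H_0=0$ and let $x\in D$. If $H$ is Lipschitz, we set $\int H\,dx:=H_Tx_T-\int_0^T\dot H_tx_t\,dt$. If $H=\sum_ih_i\one_{(t_{i-1},t_i]}$ is a step function, we set $\int H\,dx:=\sum_ih_i(x_{t_i}-x_{t_{i-1}})$. In both cases, let
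\[
\|H\|_*:=\sup\Big\{\int H\,dx\;\Big|\;x\in D,\ \|x\|_\Phi\le1\Big\}.
\]
One may restrict the supremum to $x$ with $x_T=0$. For Lipschitz $H$, this shows that
\begin{equation}\label{eq:tv}
\|H\|_*\le\Phi^{-1}(1)\int_0^T|\dot H_t|\,dt.
\end{equation}
If $\Phi=|\cdot|$, then $\|H\|_*$ is the supremum norm. If $\Phi=|\cdot|^p$ with $1<p<\infty$ and $1/p+1/q=1$, it corresponds to the norm of the space $U^q$ of Koch and Tataru \cite{kt05,hhk09}. In that case, Young's inequality \cite{you36} gives
\begin{equation}\label{eq:young}
\|H\|_*\le C_{p,s}\|H\|_s\qquad\text{for }1\le s<q,
\end{equation}
so the norm does not control the total variation.

Let $\Y$ be a Banach lattice of random variables with continuous inclusions $L^\infty\subset\Y\subset L^1$. Assume that $\|\eta^\nu\|_\Y\to0$ whenever $\eta^\nu\in L^\infty$ decrease to zero. Let $\U$ be the space of random variables for which
\[
\|\xi\|_\U:=\sup\{E|\xi\eta|\mid\eta\in L^\infty,\ \|\eta\|_\Y\le1\}
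\]
is finite. Let $\C$ be the space of processes $H=\int_0^\cdot k_t\,dt$ with $k$ bounded and optional, normed by $\big\|\|H\|_*\big\|_\Y$. Let $\Q$ be the set of $y\in\D^1$ with $y_T=0$ that have a majorant in $\U$, and let $[y]$ be the infimum of $\|\xi\|_\U$ over these majorants.

\begin{theorem}\label{thm:dual}
The dual of $\C$ can be identified with $\Q$ under the bilinear form
\[
\langle H,y\rangle:=E\int H\,dy.
\]
The dual norm of $y\in\Q$ equals $\min\{\big\|\|z\|_\Phi\big\|_\U\mid\op z=y\}$, and it lies between $[y]$ and $384[y]$.
\end{theorem}

\begin{proof}
If $z$ is a lifting of $y\in\Q$, then
\[
\langle H,y\rangle=E\int H\,dz\le\big\|\|H\|_*\big\|_\Y\,\big\|\|z\|_\Phi\big\|_\U.
\]
By Theorem~\ref{thm:maj}, $y$ thus defines a functional of norm at most $384[y]$. The functional determines $y$, by right-continuity.

Conversely, let $l$ be a functional on $\C$ of norm one, regarded as a function of $k$. By Hahn--Banach, it extends with the same bound to all bounded measurable processes $k$. By \eqref{eq:tv} and the assumption on $\Y$, the set function $B\mapsto l(\one_B)$ is countably additive and vanishes on $dt\otimes P$-null sets. Thus $l(k)=-E\int k_tz_t\,dt$ for some $z\in L^1(dt\otimes P)$.

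Let $k^1,k^2,\dots$ enumerate the nonzero deterministic step functions with rational values and break points in $\TT$. Let $H^j$ be their primitives, and set
\[
\zeta:=\sup_j\frac{|\int k^j_tz_t\,dt|}{\|H^j\|_*}.
\]
Let $\eta\in L^\infty_+$. Apply $l$ to $\pm\eta k^j/\|H^j\|_*$, where the sign and the index $j\le n$ are chosen measurably so as to attain the maximum of the first $n$ ratios. Letting $n\to\infty$ gives $E[\eta\zeta]\le\|\eta\|_\Y$. Thus $\|\zeta\|_\U\le1$.

For a function $x$ extended by zero beyond $T$ and a rational $\epsilon>0$, let $x^\epsilon_t:=\epsilon^{-1}\int_t^{t+\epsilon}x_s\,ds$. Given $t_0<\dots<t_n$ in $\TT$ and rational $h_1,\dots,h_n$, we have
\[
\sum_ih_i(x^\epsilon_{t_i}-x^\epsilon_{t_{i-1}})=\int k_tx_t\,dt
\]
for a $k$ that is zero or one of the $k^j$. If $x\in D$ and $x_T=0$, then $\|x^\epsilon\|_\Phi\le\|x\|_\Phi$ by convexity. Hence the primitive $H$ of $k$ satisfies
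\[
\|H\|_*\le\sup\Big\{\sum_ih_ic_i\;\Big|\;\sum_i\Phi(c_i)\le1\Big\}.
\]
By duality in $\reals^n$ and the definition of $\zeta$, it follows that $\|z^\epsilon\|_\Phi\le\zeta$ almost surely.

As $\epsilon\to0$, we have $z^\epsilon_t\to z_t$ for almost every $t$. On this set of times, $z/\zeta$ has bounded $\Phi$-variation (or $z$ vanishes, if $\zeta=0$), so $z$ has one-sided limits along it. Thus $\lim_\epsilon z^\epsilon_t$ exists for all $t$ and defines a cadlag version of $z$ with $z_T=0$ and $\|z\|_\Phi\le\zeta$. In particular, $z\in L^1(D)$. The process $y:=\op z$ represents $l$ on $\C$. By Theorem~\ref{thm:maj}, $\zeta+c$ is a majorant of $y$ for every $c>0$, so $y\in\Q$ and $[y]\le1$. This completes the proof.
\end{proof}

Together with Theorem~\ref{thm:main}, this gives the following.

\begin{corollary}
Let $1<p<\infty$, $\Phi=|\cdot|^p$ and $\Y=L^q$, where $1/p+1/q=1$. The dual of $\C$ consists of the $y\in\D^1$ with $y_T=0$ and $\Var_p(y)<\infty$. The dual norm lies between $\Var_p(y)^{1/p}$ and $48\Var_p(y)^{1/p}$.
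\end{corollary}

\section{Doob decomposition}\label{sec:dd}

This section shows that, for $p<2$, a process of finite mean $p$-variation has a compensator. The compensator may be slightly less regular than the lifting.

\begin{lemma}\label{lem:energy}
Let $w\in\D^1$ satisfy $w_T=0$ and $|w|\le a<\infty$ and have a drift $g$ with $|g|\le b$. Let $N:=w-\int g\,dV$. Then, for every partition, both $E\sum_i(\Delta_iw)^2$ and $E(N_T-N_0)^2$ are at most $2ab\,EV_T$.
\end{lemma}

\begin{proof}
We may assume that $\tau_0=0$ and $\tau_n=T$. Then $\sum_i(\Delta_iw)^2\le-2\sum_iw_{\tau_{i-1}}\Delta_iw$, which gives the first bound. By Fatou's lemma, the quadratic variation satisfies $E[w]_T\le2ab\,EV_T$. Since $B:=\int g\,dV$ is predictable and of finite variation, $[N,B]$ is a local martingale. As $[N]\le[w]-2[N,B]$, localization gives $E[N]_T\le E[w]_T$.
\end{proof}

\begin{theorem}\label{thm:dd}
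Let $1<p<2$ and let $y\in\D^1$ have $\Var_p(y)<\infty$. Then $y=M+A$, where $M$ is a martingale and $A$ is a predictable cadlag process with $A_0=0$ whose paths have finite $r$-variation for every $r>p$. This is the only decomposition of $y$ into a local martingale and a predictable cadlag process that starts at $0$ and has finite $r$-variation for some $r<2$. If $y$ is bounded, then $E\sum_i(\Delta_iy)^2$ is bounded uniformly over partitions.
\end{theorem}

\begin{proof}
We may assume that $y_T=0$. Let $\alpha:=1/p>1/2$ and let $V$ be the clock of Lemma~\ref{lem:value}, so that \eqref{eq:clock} holds with $\phi(h)=h^\alpha$. For $k\ge0$, let $y^{(k)}$ be given by Lemma~\ref{lem:approx} with $h=2^{-k}$. Write $y^{(k)}=M^k+A^k$, where $A^k=\int g^kdV$ and $M^k$ is a martingale. We have
\[
|y-y^{(k)}|\le2^{-k\alpha},\qquad|g^k|\le2^{k(1-\alpha)}.
\]
Lemma~\ref{lem:energy} applies to $y^{(k+1)}-y^{(k)}$ with $2ab=12\cdot2^{k(1-2\alpha)}$, and the square roots of these numbers are summable. If $y$ is bounded, the lemma applies also to $y^{(0)}$, and the last claim follows from Minkowski's inequality. In any case, $M^k$ converges uniformly, almost surely, to a martingale $M$ with
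\[
E(M_T-M^k_T)^2\le C2^{k(1-2\alpha)}.
\]
Thus $A^k$ converges uniformly to $A:=y-M$, which is therefore predictable and starts at $0$.

Fix $r\in(p,2)$. The sets $I_{k,i}:=\{t\mid i2^{-k}\le V_t<(i+1)2^{-k}\}$ are left-closed intervals whose end points are stopping times. At most $n_k:=2^k(1+V_T)$ of them are nonempty. Let $o_{k,i}$ be the oscillation of $M-M^k$ on $I_{k,i}$. By Doob's inequality on each interval, the variables $\theta_k:=2^{k(\alpha-1/2)}(\sum_io_{k,i}^2)^{1/2}$ are bounded in $L^2$. Since $A=(y-y^{(k)})+A^k-(M-M^k)$,
\[
\osc(A;I_{k,i})\le3\cdot2^{-k\alpha}+o_{k,i}.
\]
By H\"older's inequality,
\begin{align*}
O_k:=\Big(\sum_i\osc(A;I_{k,i})^r\Big)^{1/r}&\le3\cdot2^{-k\alpha}n_k^{1/r}+n_k^{1/r-1/2}\Big(\sum_io_{k,i}^2\Big)^{1/2}\\
&\le(1+V_T)^{1/r}2^{k(1/r-\alpha)}(3+\theta_k).
\end{align*}
Since $1/r<\alpha$, we have $\sum_kO_k<\infty$ almost surely.

Let $\hat A^k$ be the step function that, on each nonempty $I_{k,i}$, equals the value of $A$ at the left end point. On $I_{k,i}$, the difference $\hat A^{k+1}-\hat A^k$ is first zero and then possibly a constant bounded by $\osc(A;I_{k,i})$. Thus $\|\hat A^{k+1}-\hat A^k\|_r\le2O_k$. Since $\|A-\hat A^k\|\le O_k\to0$, we get $\|A\|_r\le\|\hat A^0\|_r+2\sum_kO_k<\infty$.

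Finally, the difference of two such compensators is a predictable local martingale, so it is continuous. Having finite $r$-variation for some $r<2$, it has zero quadratic variation, and so it vanishes.
\end{proof}

\begin{example}\label{ex:sharp}
For every $p\in(1,2)$, there is a bounded process $y$ with $\Var_p(y)<\infty$ that has a lifting with $1/p$-H\"older paths, but whose compensator almost surely has infinite $p$-variation.
\end{example}

\begin{proof}
Let $T=1$ and $\alpha=1/p$. Let $\epsilon_I$ be independent symmetric signs indexed by the dyadic intervals $I=[a,b)\subset[0,1)$. Take the usual augmentation of the filtration that reveals $\epsilon_I$ at time $\inf I$. Let $y:=\sum_{k\ge0}w_k$, where
\[
w_k(t):=\sum_{|I|=2^{-k}}|I|^\alpha\epsilon_I\Big(\one_{\{t\ge\inf I\}}-\frac{|I\cap[0,t]|}{|I|}\Big).
\]
For the clock $V_t=t$, the process $w_k$ is bounded by $2^{-k\alpha}$ and has a drift bounded by $2^{k(1-\alpha)}$. Summing over $k$, we get \eqref{eq:clock} with $\phi(h)=Ch^\alpha$. Thus $\Var_p(y)<\infty$, and Theorem~\ref{thm:clock} gives a H\"older lifting. The proof of Theorem~\ref{thm:dd} applies with the partial sums of the series in place of $y^{(k)}$. It shows that the compensator is
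\[
A_t=-\sum_I|I|^{\alpha-1}\epsilon_I|I\cap[0,t]|.
\]

The increment $A(J)$ of $A$ over a dyadic interval $J$ satisfies
\[
-\frac{A(J)}{|J|^\alpha}=\sum_{I\supseteq J}\Big(\frac{|J|}{|I|}\Big)^{1-\alpha}\epsilon_I+\zeta_J,\qquad\zeta_J:=\sum_{I\subsetneq J}\Big(\frac{|I|}{|J|}\Big)^\alpha\epsilon_I.
\]
The first sum is bounded by a constant $c$. The law of $\zeta_J$ does not depend on $J$, and it has unbounded support because the coefficients are not summable. Fix $L>c$ and $t\in[0,1)$. The event that $|\zeta_J|>L$ for infinitely many $J\ni t$ has positive probability. It is a tail event, so it has probability one. By Fubini's theorem, the maximal dyadic intervals with $|\zeta_J|>L$ almost surely cover almost all of $[0,1)$. They are disjoint, and the sum of $|A(J)|^p$ over them is at least $(L-c)^p$. Since $L$ was arbitrary, $\|A\|_p=\infty$.
\end{proof}

\section{Good integrators}\label{sec:int}

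This section extends the Bichteler--Dellacherie theorem. Let $1<p<\infty$, $1/p+1/q=1$ and $\Phi=|\cdot|^p$. A process is {\em simple} if it has the form $H=\sum_ih_i\one_{(\tau_{i-1},\tau_i]}$ for a partition $(\tau_i)$ and bounded $\F_{\tau_{i-1}}$-measurable $h_i$. Simple processes form an algebra. By H\"older's inequality,
\begin{equation}\label{eq:atom}
\|H\|_*\le\Big(\sum_i|h_i|^q\Big)^{1/q}.
\end{equation}
We call an adapted cadlag process $X$ a {\em $p$-integrator} if the set
\[
K:=\Big\{\int H\,dX\;\Big|\;H\text{ simple},\ \|H\|_*\le1\text{ a.s.}\Big\}
\]
is bounded in probability. For $p=1$, this would be the classical notion of a good integrator. The property is invariant under equivalent changes of measure.

We use the following consequence of \cite[Theorem~1]{yan80}. Let $K'\subset L^1$ be convex with $0\in K'$, and assume that $\sup_{\xi\in K'}P(\xi>t)\to0$ as $t\to\infty$. Then there is a probability $Q\sim P$ with bounded density such that $\sup_{\xi\in K'}E^Q\xi<\infty$.

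\begin{theorem}\label{thm:bd}
For an adapted cadlag process $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is a $p$-integrator,
\item[(b)] under some $Q\sim P$, we have $X\in\D^1$ and $\Var_p(X)<\infty$,
\item[(c)] under some $Q\sim P$, $X$ is the optional projection of a $z\in L^1(D)$ with $E^Q\|z\|_p^p<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (b) and (c) are equivalent by Theorem~\ref{thm:main}.

Assume (a). After a first change of measure, we may assume that $E\|X\|<\infty$. Let $K'\subset L^1$ be the convex hull of the variables $\sum_i(h_i\Delta_iX-|h_i|^q)$, taken over all partitions and coefficients of simple processes. We verify the hypothesis of Yan's theorem. An element of $K'$ with convex weights $c_j$ is at most $\int H\,dX-\Lambda_T$, where
\[
H=\sum_jc_j\sum_ih^j_i\one_{(\tau^j_{i-1},\tau^j_i]},\qquad\Lambda_t=\sum_jc_j\sum_i|h^j_i|^q\one_{\{\tau^j_{i-1}<t\}}.
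\]
The process $\Lambda$ is simple, left-continuous and nondecreasing. By \eqref{eq:atom} and concavity, $\|H\one_{(0,t]}\|_*\le\Lambda_t^{1/q}$ for all $t$. Thus
\[
\xi_n:=2^{-n/q}\int H\one_{\{\Lambda\le2^n\}}dX\in K\qquad\forall n\ge0.
\]
Let $\beta:=1/(2p)$, choose $n_0$ with $\Lambda_T\le2^{n_0}$, and set $\zeta:=\max_{n\le n_0}2^{-n\beta}|\xi_n|$. At each $\omega$, take the least $n\ge0$ with $\Lambda_T\le2^n$. Then $\int H\,dX=2^{n/q}\xi_n$ and $2^n\le1+2\Lambda_T$. Since $1/q+\beta=1-\beta$,
\[
\int H\,dX-\Lambda_T\le\zeta(1+2\Lambda_T)^{1-\beta}-\Lambda_T\le C_p(1+\zeta)^{1/\beta}.
\]
For real numbers $a_n$, at least half of the choices of signs give $|\sum_n\pm a_n|\ge\max_n|a_n|$. Since $K$ is convex and symmetric, each sum $\sum_{n\le n_0}\pm2^{-n\beta}\xi_n$ belongs to $cK$, where $c:=\sum_{n\ge0}2^{-n\beta}$. Hence
\[
P(\zeta>t)\le2\sup_{\xi\in K}P(c|\xi|>t),
\]
and the right side tends to zero and does not depend on the element of $K'$.

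Let $Q$ be given by Yan's theorem. Then $E^Q\|X\|<\infty$, and $E^Q\sum_i(h_i\delta_iX-|h_i|^q)$ is bounded above uniformly, where $\delta_i$ is computed under $Q$. The supremum of $h\delta-|h|^q$ over $h\in\reals$ is a positive constant times $|\delta|^p$. Maximizing over bounded $h_i$ and using monotone convergence, we get (b).

Assume now (b). We may take $Q=P$. We first reduce to the case of bounded $X$. Let $\rho:=\inf\{t\mid|X_t|>c\}$, with $\inf\emptyset=\infty$, and let $J_t:=X_\rho\one_{\{\rho\le t\}}$. The process $J$ has integrable variation, and its compensator $B$, being predictable, has locally bounded variation. Choose $\rho'\in\T$ such that the variation of $B$ on $[0,\rho']$ is bounded. The process $X\one_{[0,\rho)}=X_{\cdot\wedge\rho}-J$, stopped at $\rho'$, is bounded. It has finite mean $p$-variation, since $\delta J=\delta B$. It coincides with $X$ on $\{\rho=\infty,\ \rho'=T\}$, whose probability can be made arbitrarily close to one. It thus suffices to prove (a) when $|X|\le1$.

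Let $H$ be simple with $\|H\|_*\le1$, and let $\eta$ be the martingale closed by the sign of $\int H\,dX$. By the martingale property, $E[\eta_Th_i\Delta_iX]=E[h_i\Delta_i(\eta X)]$. If $z$ is a lifting of $\eta X$, then
\[
E\Big|\int H\,dX\Big|=E\int H\,d(\eta X)=E\int H\,dz\le E\|z\|_p.
\]
By Theorem~\ref{thm:main}, it remains to bound $\Var_p(\eta X)$ uniformly over martingales with $|\eta|\le1$. Along any partition,
\[
\delta_i(\eta X)=\eta_{\tau_{i-1}}\delta_iX+e_i,\qquad e_i:=E_{\tau_{i-1}}[\Delta_i\eta\,\Delta_iX].
\]
We have $|e_i|\le4$ and $E\sum_i(\Delta_i\eta)^2\le1$. If $p\ge2$, then $|e_i|^p\le4^{p-1}E_{\tau_{i-1}}(\Delta_i\eta)^2$, so $E\sum_i|e_i|^p\le4^{p-1}$. If $p<2$, then
\[
E\sum_i|e_i|^p\le4^{p-1}E\sum_i|e_i|\le4^{p-1}\Big(E\sum_i(\Delta_iX)^2\Big)^{1/2},
\]
which is uniformly bounded by the last claim of Theorem~\ref{thm:dd}. This proves (a).
\end{proof}

For $p<2$, the theorem leads to a statement that involves only variation norms and the original measure. Recall that simple processes vanish at time $0$, so $\|H\|\le\|H\|_s$ for all $s\ge1$.

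\begin{corollary}\label{cor:young}
Let $1\le p<2$ and $1/p+1/q=1$. For an adapted cadlag process $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] for every $s\in[1,q)$, the set $\{\int H\,dX\mid H\text{ simple},\ \|H\|_s\le1\}$ is bounded in probability,
\item[(b)] for every $r>p$, $X$ is the sum of a local martingale and an adapted cadlag process of finite $r$-variation.
\end{enumerate}
In particular, $X$ is a Young semimartingale if and only if the set in (a) is bounded in probability for some $s>2$.
\end{corollary}

\begin{proof}
Assume (b) and let $s<q$. Choose $r>p$ with $1/r+1/s>1$ and write $X=M+A$ accordingly. The integrals with respect to $M$ are bounded in probability, since $|H|\le1$. Those with respect to $A$ are at most $C\|A\|_r$ in absolute value, by \eqref{eq:young}.

Assume (a) and let $p<p_1<r<2$. Let $s<q$ be the exponent conjugate to $p_1$, and define $\|H\|_*$ with $\Phi=|\cdot|^{p_1}$. For $t_0<\dots<t_n$, the function $x=\sum_jc_j\one_{[t_{j-1},t_j)}$ satisfies
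\[
\|x\|_{p_1}\le2\Big(\sum_j|c_j|^{p_1}\Big)^{1/p_1},\qquad\int H\,dx=\sum_jc_j(H_{t_{j-1}}-H_{t_j}).
\]
Thus $\|H\|_s\le2\|H\|_*$, so $X$ is a $p_1$-integrator. By Theorems~\ref{thm:bd} and \ref{thm:dd}, $X=M+A$, where $A$ has finite $r$-variation and $M$ is a martingale under some $Q\sim P$. By Girsanov's theorem, $M$ is a semimartingale under $P$. Moving its finite variation part into $A$ gives (b).

For the last claim, boundedness for some $s>2$ implies (a) with $q=s$. Conversely, a Young semimartingale satisfies (b) for some $p<2$.
\end{proof}

\begin{remark}
Condition (a) of Corollary~\ref{cor:young} persists when the filtration is made smaller. Thus a Young semimartingale remains one in every smaller filtration that satisfies the usual conditions and to which it is adapted. For semimartingales, this is Stricker's theorem \cite{str77}.
\end{remark}

\end{document}
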